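\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
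\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}

\title[Weak approximation for random conic bundles]{Weak approximation for random conic bundles with six or seven singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that weak approximation holds for $100\%$ of diagonal conic bundles over $\Q$ with six or seven singular fibers. These surfaces are birational to del Pezzo surfaces of degree $2$ or $1$ with two conic fibrations. For $100\%$ of all del Pezzo surfaces of these degrees with a conic fibration, we prove weak approximation away from a bounded number of large primes.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A conjecture of Colliot-Th\'el\`ene and Sansuc predicts that the rational points of a smooth projective geometrically rational surface over a number field are dense in its Brauer--Manin set. When the Brauer group consists of constant classes, the prediction is \emph{weak approximation} (Definition \ref{def:WA}). For a conic bundle $\pi\colon X\to\P^1$, the difficulty grows with the number $r$ of singular geometric fibers. The conjecture is known for $r\leq 5$ \cite{CTSSD,CT,SaSk}, and for all $r$ under Schinzel's hypothesis \cite{CTS,CTSD}. For $r\geq 6$ the unconditional results concern special configurations of singular fibers. For instance, Swinnerton-Dyer \cite{SD99} treats $y^2-az^2=f(t)$ with $f$ the product of a quadratic and a quartic, and Browning, Matthiesen and Skorobogatov \cite{BMS} treat conic bundles over $\Q$ whose singular fibers lie above rational points.

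This paper concerns $r=6$ and $r=7$, where $X$ is birational to a del Pezzo surface of degree $8-r$ and so acquires a second conic fibration. Demeio and Streeter \cite[Thm.~1.1]{DS} proved that a surface with a rational point and two distinct conic fibrations satisfies \emph{weak weak approximation}, provided that no point is singular on a fiber of each. With Winter \cite{DSW}, they obtained the same conclusion for del Pezzo surfaces of degree $2$ with a sufficiently general rational point. Both theorems discard an unspecified finite set of places.

One may also ask about a random conic bundle over $\Q$. Skorobogatov and Sofos \cite{SkSo} showed that a positive proportion of diagonal conic bundles have a rational point, and Frei and Sofos \cite{FS} showed that $100\%$ satisfy the Hasse principle; see also \cite{BST,Dia} for norm equations. These arguments produce finitely many soluble fibers on each surface, whereas weak approximation imposes infinitely many conditions on a single surface.

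We shall make the geometric method uniform in families and combine it with the statistical one. The outcome is weak approximation with no place discarded and no rational point assumed.

\subsection{Results}
A \emph{type} is one of the five triples
\[
\mathbf d=(d_0,d_1,d_2)\in\{(2,2,2),\ (0,2,4),\ (0,0,6),\ (1,3,3),\ (1,1,5)\},
\]
and we put $r=d_0+d_1+d_2$. A \emph{matrix of type $\mathbf d$} is a symmetric matrix $F=(F_{ij})_{0\le i,j\le 2}$ of binary forms with $\deg F_{ij}=(d_i+d_j)/2$. It defines a surface
\[
X_F\colon\quad \sum_{i,j}F_{ij}(t)x_ix_j=0
\]
in a $\P^2$-bundle over $\P^1$. This surface is a smooth conic bundle with $r$ singular fibers exactly when $\Delta(F):=\disc(\det F)$ is non-zero. Every smooth conic bundle with six or seven singular fibers and no section arises in this way.

\begin{theorem}\label{thm:diag}
Fix a type $\mathbf d$, and fix a non-zero integer $f_i$ for each $i$ with $d_i=0$. For $d_i>0$, let $f_i$ range over the integral binary forms of degree $d_i$. Then, for $100\%$ of the triples $(f_0,f_1,f_2)$ ordered by height, the surface
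\[
X\colon\quad f_0(t)x_0^2+f_1(t)x_1^2+f_2(t)x_2^2=0
\]
is smooth and satisfies weak approximation: $X(\Q)$ is dense in $X(\R)\times\prod_pX(\Q_p)$.
\end{theorem}

\begin{remark}
The theorem is not vacuous. For $r=7$, the singular point of the fiber $f_0=0$ is rational. For $r=6$, a positive proportion of the surfaces are everywhere locally soluble, by Lemma \ref{lem:sieve}(i). In type $(2,2,2)$, almost all of the surfaces are themselves del Pezzo surfaces of degree $2$.
\end{remark}

Type $(0,0,6)$ gives the following statement about generalized Ch\^atelet surfaces.

\begin{corollary}
Let $a$ be a non-zero integer. For $100\%$ of sextic polynomials $f\in\Z[t]$, the surface $y^2-az^2=f(t)$ satisfies weak approximation.
\end{corollary}

Every del Pezzo surface of degree $2$ (resp.\ $1$) with a conic fibration is of the form $X_F$ with $F$ of type $(2,2,2)$ (resp.\ $(1,3,3)$), and the general such $X_F$ is del Pezzo. For these larger families we prove the following.

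\begin{theorem}\label{thm:full}
Let $\mathbf d$ be $(2,2,2)$ or $(1,3,3)$. For $100\%$ of the integral matrices $F$ of type $\mathbf d$ and height at most $H$, the closure of $X_F(\Q)$ contains every adelic point whose reduction modulo each prime $p>H$ is a smooth point of $X_F\bmod p$. Moreover, for $100\%$ of these $F$, the surface $X_F$ satisfies weak approximation off the set
\[
\{p>H : p^2\mid\Delta(F)\},
\]
which has at most $3r-3$ elements.
\end{theorem}

The geometric half of the argument applies to every surface and every number field.

\begin{theorem}\label{thm:uniform}
There is an absolute constant $p_0$ with the following property. Let $K$ be a number field, let $F$ be a matrix of any type over $\cO_K$ with $\Delta(F)\neq0$, and put $X=X_F$. Let $S$ consist of the archimedean places, the places above primes $p\le p_0$, and the places with $v(\Delta(F))\geq2$. Then the closure of $X(K)$ in $\prod_vX(K_v)$ has the form
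\[
\mathcal U\times\prod_{v\notin S}X(K_v),\qquad \mathcal U\subset\prod_{v\in S}X(K_v)\ \text{ open and closed}.
\]
\end{theorem}

\begin{remark}
A surface with two distinct conic fibrations is birational to a conic bundle with $r\le7$ \cite{Isk96}. Hence Theorem \ref{thm:uniform}, together with the known case $r\leq5$, contains \cite[Thm.~1.1]{DS}. What matters for Theorem \ref{thm:diag} is that $p_0$ is absolute and that mild bad reduction is allowed, because a random surface has bad reduction at some very large primes.
\end{remark}

\begin{remark}
We do not prove the conjecture of Colliot-Th\'el\`ene and Sansuc for every surface with $r=6$ or $7$. Nor can we remove the exceptional primes from Theorem \ref{thm:full}. The standard conjecture on squarefree values of polynomials would remove them, but the required estimate is available to us only in the diagonal case. Section \ref{sec:limit} explains why our geometric construction cannot handle these primes.
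\end{remark}

The proof has three steps. First, we move rational points along the conics of two fibrations, following \cite{Str,DS}; a precursor is Swinnerton-Dyer's work on cubic surfaces \cite{SD01}. Two fixed fibrations do not always suffice \cite[\S6]{DS}, so we let the second one vary in a rational family, obtained by elementary transformations. Such transformations were used by Koll\'ar and Mella \cite{KM} to study unirationality. This gives an equivalence relation on the soluble fibers at each place, and the closure of the rational points is a union of products of equivalence classes.

Second, we show that there is only one class at a large place of good or mildly bad reduction. At any other place there are finitely many classes, uniformly as $F$ varies in a small neighborhood. Weak approximation is thus reduced to finding rational points in finitely many prescribed open sets.

Third, we find these points for almost all $F$ by a second moment argument. We detect soluble fibers by prime values and reciprocity, as in \cite{CTS}, and average over the coefficients, as in \cite{SkSo}. A squarefree sieve, resting on work of Bhargava, Shankar and Wang \cite{BSW}, shows that a diagonal surface rarely has worse than mild reduction at a large prime.

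\subsection{Conventions}
A \emph{local field} is a completion of a number field. The \emph{height} of a tuple of integral forms is the largest absolute value of a variable coefficient. A property holds for $100\%$ of tuples if the proportion of tuples of height at most $H$ having it tends to $1$ as $H\to\infty$. When a form is evaluated at a point of $\P^1$ over $\Q$ or over a non-archimedean local field, we use primitive integral coordinates.

\subsection{Notation}
We put $\delta=8-r$, so that $K_{X_F}^2=\delta\in\{1,2\}$. For $F$ defined over a field $k$, we write $\Omega_F(k)$, or just $\Omega(k)$, for the set of $t\in\P^1(k)$ such that $\pi^{-1}(t)$ is smooth and has a $k$-point. We write $\varphi$ for Euler's function and $\tau$ for the divisor function.

\section{Background}
\subsection{Weak approximation}
\begin{definition}\label{def:WA}
Let $X$ be a smooth variety over a number field $K$ and $S$ a finite set of places. Then $X$ satisfies \emph{weak approximation off $S$} if $X(K)$ is dense in $\prod_{v\notin S}X(K_v)$. It satisfies \emph{weak approximation} if this holds for $S=\emptyset$, and \emph{weak weak approximation} if it holds for some $S$.
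\end{definition}
With this definition, weak approximation includes the Hasse principle. We will use that smooth $K$-rational varieties satisfy weak approximation.

\subsection{Conic bundles}\label{ss:conic}
\begin{definition}
A matrix $F$ over a field of characteristic not $2$ is \emph{admissible} if $\det F$ is non-zero and has at least $r-1$ distinct geometric zeros. We denote by $V$ the $\Z[1/2]$-scheme of admissible matrices of a given type, by $\cX\to V$ the universal surface, and by $\cX^{\sm}$ the smooth locus of this morphism.
\end{definition}

Let $F$ be admissible over an algebraically closed field. Diagonalizing $F$ formally near a zero $t=0$ of $\det F$, we find three kinds of singular fiber.
\begin{enumerate}[label=(\Roman*)]
\item $x_0x_1=tx_2^2$. The surface is smooth along the fiber, which is a pair of $(-1)$-curves.
\item $x_0x_1=t^2x_2^2$. There is one ordinary double point. On the minimal resolution the fiber is a chain with self-intersections $(-1,-2,-1)$.
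\item $x_0^2=tx_1x_2$. The fiber is a double line through two ordinary double points. On the minimal resolution it is a chain $(-2,-1,-2)$.
\end{enumerate}
At most one fiber is of kind II or III. The minimal resolution is obtained from a $\P^1$-bundle by blowing up a point in each of these fibers and then, in kinds II and III, a tangent direction at that point. The direction is transverse to the fiber in kind II and along the fiber in kind III. In kinds I and II we may choose which of the two lines survives in the $\P^1$-bundle.

Now let $k$ be a non-archimedean local field of odd residue characteristic, with ring of integers $\cO$ and uniformizer $\varpi$. For $F$ over $\cO$, we write $X_F(k)^\circ$ for the open set of points which reduce to smooth points of the special fiber. If $\varpi^2\nmid\Delta(F)$, then $F\in V(\cO)$. This is because the discriminant hypersurface is singular at $0$ and at each binary form with fewer than $r-1$ distinct zeros.

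\begin{lemma}\label{lem:sing}
Let $F\in V(\cO)$, let $x\in X_F(k)\setminus X_F(k)^\circ$, and put $t=\pi(x)$.
\begin{enumerate}[label=(\roman*)]
\item We have $\varpi^2\mid\det F(t)$.
\item There is $F'\equiv F\bmod\varpi^2$ with $\Delta(F')=0$ which differs from $F$ in at most one entry $F_{ii}$. If $F$ is diagonal, then $\varpi\mid F_{ii}(t)$ for this index $i$.
\end{enumerate}
In particular, $X_F(k)^\circ=X_F(k)$ if $\varpi^2\nmid\Delta(F)$.
\end{lemma}
\begin{proof}
View $x$ as a primitive isotropic vector of $F(t)$. As its reduction is singular, $F(t)x\equiv0\bmod\varpi$. Taking $x$ as the first vector of a basis gives (i).

Choose $i$ with $x_i$ a unit, and let $\Phi=0$ be the equation of $X_F$ in a standard affine chart $x_i=1$ containing the reduction of $x$. That reduction is an ordinary double point, so Hensel's lemma gives a critical point $x'\equiv x\bmod \varpi$ of $\Phi$. Taylor expansion at $x'$ shows that $\varpi^2\mid\Phi(x')$. The surface $\Phi=\Phi(x')$ is singular and is obtained by changing one coefficient of $F_{ii}$. The last assertion of (ii) follows from $F(t)x\equiv0$.
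\end{proof}

The \emph{elementary transformation} at a point of a smooth fiber blows up the point and contracts the strict transform of the fiber. The new fiber is smooth, and the transformation is undone by the one centered at the image of the contracted curve. The construction works in families.

Suppose, in characteristic $0$, that $X'$ is obtained from an admissible $X_F$ by elementary transformations and that $-K_{X'}$ is ample. Then $|-\frac2\delta K_{X'}|$ makes $X'$ a double cover of $\P^2$ or of a quadric cone, compatibly with base change in families \cite{Dem}. Let $\iota$ be the covering involution, that is, the Geiser or Bertini involution. It preserves every smooth anticanonical curve $E$, and
\begin{equation}\label{eq:iota}
z+\iota(z)\sim-\tfrac2\delta K_{X'}|_E\qquad(z\in E).
\end{equation}
We call $\pi':=\pi\circ\iota$ the \emph{dual fibration} (cf.\ \cite{Isk79}). Let $C$ be a fiber of $\pi$. As $X'/\iota$ has Picard rank one and $-K_{X'}\cdot C=2$, the class $C+\iota^*C$ is numerically $-\frac4\delta K_{X'}$. Hence $(\pi,\pi')\colon X'\to\P^1\times\P^1$ is finite of degree $e:=8/\delta\le8$.

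\subsection{Analytic tools}\label{ss:tools}
We use the following known estimates. Here $\mathcal E(y;q,a)$ denotes $\sum_{p\le y,\ p\equiv a\bmod q}\log p-y/\varphi(q)$, for $\gcd(a,q)=1$, and $A>0$ is arbitrary.
\begin{enumerate}[label=(A\arabic*)]
\item\label{Ek} \emph{The geometric sieve} \cite[Thm.~3.3]{Bha}. Let $Z\subset\A^n_\Z$ be closed, with $Z_\Q$ of codimension at least $2$. For $B$ large, the number of $x\in\Z^n\cap[-R,R]^n$ lying in $Z$ modulo some prime $p>B$ is $O_Z(R^n/B+R^{n-1})$.
\item\label{BSW} \emph{Square divisors of discriminants} \cite[Thm.~5]{BSW}. For $n\geq3$, only $o(H^{n+1})$ integral binary $n$-ic forms of height at most $H$ have discriminant divisible by the square of a prime $p>H$.
\item\label{SW} \emph{Siegel--Walfisz} \cite[Ch.~22]{Dav}. We have $\mathcal E(y;q,a)\ll_Ay(\log y)^{-A}$.
\item\label{BDH} \emph{Barban--Davenport--Halberstam} \cite[Ch.~29]{Dav}. We have
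\[
\sum_{q\le y^{3/4}}\ \sum_{a\in(\Z/q)^\times}\mathcal E(y;q,a)^2\ll_Ay^2(\log y)^{-A}.
\]
\item\label{HB} \emph{Bilinear sums of Jacobi symbols} \cite[Cor.~4]{HB}. If $|\alpha_m|,|\beta_n|\le1$, then
\[
\sum_{m,n\le R,\ m\text{ odd}}\alpha_m\beta_n\Bigl(\frac nm\Bigr)\ll_\varepsilon R^{3/2+\varepsilon}.
\]
\end{enumerate}

\section{Auxiliary varieties}\label{sec:aux}
In this section we construct a rational family of del Pezzo models of $X_F$, such that every smooth point of $X_F$ lies on a smooth dual fiber in some model. We start with a single point.

\begin{lemma}\label{lem:model}
Let $F$ be admissible over an algebraically closed field $k$ of characteristic $0$. Let $P$ be a smooth point of $X=X_F$, and let $t_0\neq\pi(P)$ be a point with smooth fiber. There is a surface $X'$, obtained from $X$ by an even number of elementary transformations above $t_0$, such that $-K_{X'}$ is ample and $P$ lies on a smooth fiber of $\pi'$.
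\end{lemma}
\begin{proof}
Present the minimal resolution $\widetilde X$ as a blowup of a Hirzebruch surface $\Sigma_j$ as in \S\ref{ss:conic}, in such a way that one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $P$ lies on no curve contracted by $\widetilde X\to\Sigma_j$;
\item $P$ is the singular point of a fiber of kind I;
\item $P$ lies on the $(-1)$-curve of a fiber of kind III, away from the $(-2)$-curves.
\end{enumerate}
Contracting the other line in a fiber of kind I not containing $P$ changes the parity of $j$. So we may assume that $j$ is even.

We first build the desired surface directly. Choose a double cover $E\to\P^1$ of genus one. Among the zeros of $\det F$ and the point $\pi(P)$, we require it to be branched exactly below the fiber of kind III, if there is one, and at $\pi(P)$ in case (b). Choose $p_\theta\in E$ above each zero $\theta$ of $\det F$. Choose $P'\in E$ above $\pi(P)$, distinct from all the $p_\theta$ in case (a). Let $c$ be the class of a fiber of $E\to\P^1$, and put $\mathfrak p=\sum_\theta\operatorname{ord}_\theta(\det F)\,p_\theta$.

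For $\lambda\in\Pic^2(E)\setminus\{c\}$, the pencils $|c|$ and $|\lambda|$ embed $E$ in $\P^1\times\P^1$ with bidegree $(2,2)$. Blow up each $p_\theta$, and at a double zero $\theta$ also blow up the tangent direction of $E$ at $p_\theta$. The resulting surface $\widetilde X_\lambda$ has the same kinds of singular fibers as $\widetilde X$, and $P'$ is in the same position (a), (b) or (c) as $P$. The strict transform of $E$, still written $E$, is anticanonical, with $E^2=\delta>0$ and $-K|_E=2c+2\lambda-\mathfrak p$.

Let $\Gamma$ be an irreducible curve with $\Gamma\cdot E=0$. By the Hodge index theorem and adjunction, $\Gamma^2=-2$. So, in the standard basis of the Picard group, the class of $\Gamma$ lies in a finite set independent of $\lambda$. Its restriction to $E$ is trivial. It also equals $n\lambda$ plus a class independent of $\lambda$, where $n$ is the degree of $\Gamma$ over the base $\P^1$. For all but finitely many $\lambda$ this forces $n=0$. Contracting the $(-2)$-curves in the fibers then gives a surface $X_\lambda$ with ample anticanonical class. By \eqref{eq:iota},
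\[
\iota(P')\sim\tfrac2\delta(2c+2\lambda-\mathfrak p)-P'.
\]
Thus, after excluding finitely many more $\lambda$, the point $\iota(P')$ lies on a smooth fiber of $\pi$. This means that $P'$ lies on a smooth fiber of $\pi'$. Fix such a $\lambda$.

It remains to compare $X$ with $X_\lambda$. Trivialize $\Sigma_j$ over $\A^1=\P^1\setminus\{t_0\}$. Let $\theta$ be $\pi(P)$ or a zero of $\det F$. Some element of $\SL_2(k[t]/(t-\theta)^2)$ carries the blowup centers of $\widetilde X$ above $\theta$ to those of $\widetilde X_\lambda$, and carries $P$ to $P'$ if $\theta=\pi(P)$. Indeed, this group is transitive on pairs of disjoint sections, which suffices except in case (c). In that case, place the center at $(t,x)=(\theta,0)$. Then $(t-\theta)/x^2$ is a coordinate on the $(-1)$-curve, equal to $0$ and $\infty$ at the two $(-2)$-curves, and we rescale $x$.

The group $\SL_2(k[t])$ surjects onto the product of these groups, since they are generated by elementary matrices. We obtain an isomorphism between $\Sigma_j$ and $\P^1\times\P^1$ over $\A^1$ which identifies $(X,P)$ with $(X_\lambda,P')$ over $\A^1$. It is a composite of elementary transformations above $t_0$, and their number is even because $j$ is even.
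\end{proof}

We now parametrize sequences of elementary transformations, working over $\Q$ at first. Fix a very ample line bundle $\mathcal L$ on the ambient $\P^2$-bundle $\mathbf P$.

\begin{definition}
Let $Y_0\subset V\times H^0(\mathbf P,\mathcal L)^2$ be the open subscheme of triples $(F,s_1,s_2)$ such that $Z:=X_F\cap\{s_1=s_2=0\}$ is finite \'etale, lies on smooth fibers of $\pi$, and is embedded in $\P^1$ by $\pi$. Let $\cX_0\to Y_0$ be the pullback of $\cX$. Given $\cX_n\to Y_n$, let $Y_{n+1}$ be the Weil restriction, along $\pi(Z)\to Y_n$, of the smooth conic $\cX_n|_{\pi(Z)}$. Let $\cX_{n+1}\to Y_{n+1}$ be the elementary transformation along the tautological section.
\end{definition}

Thus a point $y$ of $Y_n$ prescribes $n$ successive elementary transformations above each point of $\pi(Z)$. We write $X_y$ for the resulting surface. Let $Y_n^+\subset Y_n$ be the open subscheme where $-K_{X_y}$ is ample. Let
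\[
\cW_n\subset Y_n^+\times_V\cX^{\sm}
\]
be the open subscheme of pairs $(y,x)$ such that $\pi(x)\notin\pi(Z)$ and $x$, viewed on $X_y$, lies on a smooth fiber of $\pi'$.

\begin{proposition}\label{prop:aux}
There are absolute constants $n$ and $p_0$ such that $Y:=Y_n^+$ and $\cW:=\cW_n$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every field $k$ of characteristic $0$ and $F\in V(k)$, the fiber $Y_F$ is a smooth $k$-rational variety.
\item The morphism $\cW\to\cX^{\sm}$ is smooth and surjective.
\item The construction extends over $\Z[1/p_0!]$, with $(\pi,\pi')$ finite of degree $e$ on every $X_y$, with $\cW\to\cX^{\sm}$ smooth, and with $\cW(\F_q)\to\cX^{\sm}(\F_q)$ surjective for every finite field of characteristic greater than $p_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For a given $F$, a general pair $(s_1,s_2)$ defines a point of $Y_0$, and $\pi(Z)$ avoids any given point. This follows from Bertini's theorem, except for the injectivity of $\pi|_Z$. For that, note that the pairs of distinct points on a common fiber form a threefold, and each pair imposes four conditions on $(s_1,s_2)$.

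The conic $\cX_n|_{\pi(Z)}$ has a section, namely $Z$ for $n=0$ and the image of the contracted divisor for $n>0$. So each fiber of $Y_{n+1}\to Y_n$ is a Weil restriction of a projective line. By induction, $Y_n\to V$ is smooth with rational fibers.

Let $(F,P)$ be a geometric point of $\cX^{\sm}$. Choose $Z$ with $\pi(P)\notin\pi(Z)$, and apply Lemma \ref{lem:model} at one point $t_0\in\pi(Z)$. Above the other points of $\pi(Z)$, alternate between a transformation and its inverse. This shows that $(F,P)$ lies in the image of $\cW_n$ for some even $n$. These images are open. They increase with even $n$, since one can append a transformation and its inverse. As $\cX^{\sm}$ is noetherian, one of them is all of $\cX^{\sm}$. This gives (i) and (ii).

The fibers of $\cW\to\cX^{\sm}$ are geometrically integral. So (iii) follows by spreading out and the Lang--Weil estimate, which is uniform in a family of finite type. The constants are absolute because there are only five types.
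\end{proof}

\section{Linked fibers}\label{sec:link}
Throughout this section $\Delta(F)\neq0$. For $y\in Y_F(k)$, the set $\Omega(k)$ is the same for $X_y$ as for $X_F$. Indeed, the two surfaces agree away from $\pi(Z)$, and both have a section over $\pi(Z)$.

\begin{definition}
Let $k$ be a local field. Two points $t,t'\in\Omega(k)$ are \emph{linked} if, for some $y\in Y_F(k)$, a smooth fiber of $\pi'$ on $X_y$ contains $k$-points $x,x'$ with $\pi(x)=t$ and $\pi(x')=t'$. A \emph{class} in $\Omega(k)$ is a class for the equivalence relation generated by links.
\end{definition}

\subsection{Moving rational points}
For $F$ over a number field $K$ and a finite set of places $S$, let $\overline\Omega_S$ be the closure of $\Omega(K)$ in $\prod_{v\in S}\Omega(K_v)$.

\begin{lemma}\label{lem:move}
The set $\overline\Omega_S$ is a union of products of classes. The closure of $X_F(K)$ in $\prod_{v\in S}X_F(K_v)$ equals the closure of $\pi^{-1}(\overline\Omega_S)$.
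\end{lemma}
\begin{proof}
Let $\mathcal P$ be the variety of triples $(y,x,x')$, where $y\in Y_F$ and $x,x'\in X_y$ lie on smooth fibers of $\pi$ and on the same smooth fiber of $\pi'$. Put $\alpha(y,x,x')=\pi(x)$ and $\beta(y,x,x')=\pi(x')$. The morphism $\alpha$ is smooth.

For $s\in\Omega(K)$, the fiber $\alpha^{-1}(s)$ is obtained from $Y_F$ by twice passing to a smooth conic bundle and an open subset. The first conic bundle is generically the constant conic $\pi^{-1}(s)$, and the second has the section $x'=x$. So $\alpha^{-1}(s)$ is smooth and $K$-rational, and it has a $K$-point $z_s$ with $x'=x$.

Let $(t_w)_{w\in S}\in\overline\Omega_S$, and suppose that $z\in\mathcal P(K_v)$ links $t_v$ to $t'_v$. Take $s\in\Omega(K)$ close to $(t_w)$. As $\alpha$ is smooth, $\alpha^{-1}(s)$ has a $K_v$-point close to $z$. By weak approximation it has a $K$-point close to $z$ at $v$ and close to $z_s$ at the other places of $S$. The image of this point under $\beta$ lies in $\Omega(K)$. It is close to $t'_v$ at $v$ and to $t_w$ at each $w\ne v$. This proves the first assertion.

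By weak approximation on conics, $\pi^{-1}(\overline\Omega_S)$ lies in the closure of $X_F(K)$. Conversely, by Proposition \ref{prop:aux}(i) and (ii), each $x\in X_F(K)$ lies on a smooth dual fiber of some $X_y$ with $y\in Y_F(K)$. Moving along that conic, we see that $x$ is a limit of $K$-points on smooth fibers of $\pi$.
\end{proof}

\subsection{Classes at an arbitrary place}
\begin{lemma}\label{lem:open}
Let $k$ be a local field and $F^*\in V(k)$, with $\Delta(F^*)\ne0$.
\begin{enumerate}[label=(\roman*)]
\item For each $x^*\in X_{F^*}(k)$, there are a neighborhood $O$ of $(F^*,x^*)$ in $\cX(k)$ and a non-empty open set $I\subset\P^1(k)$ with the following property. For $(F,x)\in O$ we have $I\subset\Omega_F(k)$, and if $x$ lies on a smooth fiber, then $\pi(x)$ is linked to every point of $I$.
\item There are finitely many non-empty open sets $I_j\subset\P^1(k)$ with the following property. For all $F$ near $F^*$, each $I_j$ lies in $\Omega_F(k)$, and each class in $\Omega_F(k)$ contains one of the $I_j$.
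\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition \ref{prop:aux}, the map $\cW(k)\to\cX^{\sm}(k)$ has an analytic section near $(F^*,x^*)$. It attaches to each nearby $(F,x)$ a smooth dual fiber $C'(F,x)$ through $x$. The morphism $\pi$ is non-constant on $C'(F^*,x^*)\cong\P^1_k$. Choose a $k$-point $x'$ of this conic at which that morphism is \'etale and with $\det F^*(\pi(x'))\neq0$. By the implicit function theorem, $C'(F,x)$ has a $k$-point above $t$ whenever $(F,x,t)$ is close to $(F^*,x^*,\pi(x'))$. This proves (i).

As $\cX\to V$ is proper, finitely many of the sets $O$ cover $X_F(k)$ for all $F$ near $F^*$. As it is smooth above $F^*$, each of them meets $X_F(k)$ for all $F$ near $F^*$. This gives (ii).
\end{proof}

\subsection{Classes at a large place}
\begin{proposition}\label{prop:large}
After enlarging the absolute constant $p_0$, the following holds. Let $k$ be a non-archimedean local field of residue characteristic $p>p_0$, and let $F\in V(\cO)$. Then $\Omega(k)\cap\pi(X_F(k)^\circ)$ lies in a single class.
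\end{proposition}
\begin{proof}
Let $\F_q$ be the residue field. Call $t\in\P^1(k)$ \emph{good} if $\det F(t)$ is a unit. Good points lie in $\Omega(k)$. All implied constants in this proof are absolute.

Let $x\in X_F(k)^\circ$ lie on a smooth fiber. By Proposition \ref{prop:aux}(iii) and Hensel's lemma, $(F,x)$ lifts to $\cW(\cO)$. The corresponding dual fiber through $x$ is isomorphic to $\P^1_\cO$. At most $re$ of its $q+1$ points over $\F_q$ lie on singular fibers of $\pi$. So $\pi(x)$ is linked to a good point.

It remains to show that any two good points $t_1,t_2$ lie in one class. Fix $y\in Y_F(\cO)$. On the special fiber of $X_y$, write $C_t$ and $C'_u$ for the fibers of $\pi$ and $\pi'$. For smooth $C_t$, the cover $\pi'\colon C_t\to\P^1$ has degree $e<p$, hence $O(1)$ branch points. A point $u$ is a branch point exactly when $C_t\cap C'_u$ is non-reduced. If $C'_u$ is reduced, this happens for only $O(1)$ values of $t$, by the Riemann--Hurwitz formula for $\pi$ on the components of $C'_u$. Moreover, at most one $C'_u$ is non-reduced, because $\pi'=\pi\circ\iota$ and the reduction of $F$ is admissible.

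We can therefore choose a good point $t_3$ such that, for $i=1,2$, the covers $C_{\bar t_i}\to\P^1$ and $C_{\bar t_3}\to\P^1$ share at most one branch point. Their geometric Galois closures have degree prime to $p$. A common subcover of these closures is then tame and branched over at most one point, so it is trivial. Hence $C_{\bar t_i}\times_{\P^1}C_{\bar t_3}$ is geometrically irreducible.

This curve has bidegree $(e,e)$ in $\P^1\times\P^1$, so it has $q+O(\sqrt q)$ points over $\F_q$. One of them lies above a point $u$ which is a branch point of neither cover and has $C'_u$ smooth. Lift $u$ to $\P^1(\cO)$. By Hensel's lemma, the dual fiber above the lift has $k$-points above $t_i$ and $t_3$. Thus both $t_1$ and $t_2$ are linked to $t_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
For $v\notin S$, the set $\Omega(K_v)$ is a single class, by Lemma \ref{lem:sing} and Proposition \ref{prop:large}. So Lemma \ref{lem:move} gives $\overline\Omega_{S'}=\overline\Omega_S\times\prod_{v\in S'\setminus S}\Omega(K_v)$ for every finite $S'\supset S$. Points on smooth fibers are dense in each $X(K_v)$. Hence the closure of $X(K)$ has the stated form, where $\mathcal U$ is the closure of $\pi^{-1}(\overline\Omega_S)$.

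By Lemma \ref{lem:open}(i), each point of $\mathcal U$ has a neighborhood whose points on smooth fibers map to a single product of classes. That product meets $\overline\Omega_S$, so it is contained in $\overline\Omega_S$. Thus $\mathcal U$ is open.
\end{proof}

\section{Soluble fibers on average}\label{sec:avg}
From now on $K=\Q$. We fix either a \emph{diagonal family}, as in Theorem \ref{thm:diag}, or a \emph{full family}, as in Theorem \ref{thm:full}. We identify its members with $\Z^N$ through their variable coefficients. Each variable entry of $F$ has degree between $1$ and $6$. For a symmetric $3\times3$ matrix $Q$, put $m(Q)=Q_{11}Q_{22}-Q_{12}^2$.

For $w\ge2$, let $S(w)$ consist of $\infty$ and the primes $p\le w$, and let $W=\prod_{p\le w}p$. Give
\[
\Lambda_w=[-1,1]^N\times\prod_{p\le w}\Z_p^N
\]
its natural probability measure. A \emph{cell} $\cC\subset\Lambda_w$ is the product of a cube and a residue class modulo a power of $W$. We write $\cC(H)$ for the set of $F\in\Z^N$ with $(F/H,(F)_{p\le w})\in\cC$. Here $F/H$ is obtained by dividing only the variable entries by $H$. Over $\R$, rescaling the $x_i$ identifies $X_{F/H}$ with $X_F$, and this respects $\Omega(\R)$ and its classes.

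\begin{proposition}\label{prop:avg}
Let $w$ be large, let $F^*\in\Lambda_w$, and let $t^*\in\prod_{v\in S(w)}\Omega_{F^*_v}(\Q_v)$. In a full family, assume that $m(F^*_v(t^*_v))\neq0$ for all $v\in S(w)$. Let $I$ be a neighborhood of $t^*$. Then every cell $\cC$ contained in a sufficiently small neighborhood of $F^*$ has the following property. For all but a proportion $O(1/w)+o(1)$ of the $F\in\cC(H)$, there is $s\in I\cap\Omega_F(\Q)$ such that $p^2\nmid\det F(s)$ for all $p>w$.
\end{proposition}

Here and in the proof, the constant in $O(1/w)$ is absolute. All other implied constants may depend on the family and on $w,F^*,t^*,I,\cC$, and $o(1)$ refers to $H\to\infty$. We put
\[
L=\log H,\qquad T=L^7,\qquad U=\lfloor H/T^{13}\rfloor .
\]

\subsection{Weights}
Represent $t^*_\infty$ by a non-zero real vector and each $t^*_p$ by a primitive vector. For $(F,t)$ near $(F^*,t^*)$, the point $t$ lies in $I$ and the conic $F(t)$ is smooth and soluble at all $v\in S(w)$. In addition, the following quantities have constant $p$-adic valuations, have constant sign, and are bounded away from zero: the entries $f_j(t)$ in a diagonal family, and $\det F(t)$ and $m(F(t))$ in a full family.

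Fix a cell $\cC$ near $F^*$, a small square $\mathcal D$ around $t^*_\infty$, and a large power $M$ of $W$ which is divisible by the modulus of $\cC$. Let $\cT$ be the set of primitive $t\in\Z^2\cap T\mathcal D$ with $t\equiv t^*\bmod M$. Its elements are pairwise non-proportional, and
\begin{equation}\label{eq:T}
|\cT|\sim\vol(\mathcal D)\,T^2M^{-2}\prod_{p>w}(1-p^{-2}).
\end{equation}
Put $\vartheta(n)=\frac{\varphi(W)}W\log n$ if $n$ is prime, and $\vartheta(n)=0$ otherwise. We define a weight $\omega(Q)$ for $Q=F(t)$, where $F\in\cC(H)$ and $t\in\cT$.

In a diagonal family, let $J=\{j:d_j>0\}$, so that $2\in J$. For $j\in J$ we have $Q_{jj}=c_jn_j$. Here $c_j$ is a fixed integer with no prime factor greater than $w$, and $n_j$ is prime to $W$ with $H\ll n_j\ll HT^6$. If two of the $n_j$ coincide, put $\omega(Q)=0$. Otherwise put
\[
\omega(Q)=\prod_{j\in J}\vartheta(n_j)\prod_{j\in J\setminus\{2\}}(1+\chi_j),\qquad
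\chi_j=\Bigl(\frac{-\prod_{i\neq j}Q_{ii}}{n_j}\Bigr).
\]
In a full family we likewise have $\det Q=cn$, with $c$ fixed and $n\gg H^3$ prime to $W$. We put
\[
\omega(Q)=\vartheta(n)\prod_{p\mid m(Q),\ p>w}\Bigl(1-\frac1p\Bigr).
\]

In both cases $0\le\omega\ll L^3$. Suppose that $\omega(Q)>0$. Then $p^2\nmid\det Q$ for $p>w$, and the conic $Q$ is soluble at every place except perhaps the prime $n_2$ (resp.\ $n$). By Hilbert reciprocity and the Hasse--Minkowski theorem, it has a rational point. So it suffices to show that
\[
\Xi(F):=\sum_{t\in\cT}\omega(F(t))
\]
is positive for all but a proportion $O(1/w)+o(1)$ of the $F\in\cC(H)$.

\subsection{Means along progressions}
Call an entry \emph{active} if it is $Q_{jj}$ with $j\in J$ in a diagonal family, or $Q_{00}$ in a full family. For an integer $1\le D\ll T^2$, let $\omega_D(Q)$ be the mean of $\omega$ over the matrices obtained by adding $MD^6u_j$ to each active entry $Q_{jj}$, where the $u_j$ run independently over $1,\dots,U$. These shifts are $O(H/T)$, and we may assume that $W$ divides $M/c_j$ (resp.\ $M/c$). So the formulae for $\omega$ still make sense. Put
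\[
\rho(D)=\prod_{p\mid D,\ p>w}\Bigl(1-\frac1p\Bigr)^{-3}.
\]

\begin{lemma}\label{lem:mean}
The following hold uniformly in $t\in\cT$ and $D$.
\begin{enumerate}[label=(\roman*)]
\item For all but a proportion $O(L^{-7})$ of the $F\in\cC(H)$, we have $\omega_D(F(t))\le(1+o(1))\rho(D)$.
\item For all but a proportion $O(1/w)+o(1)$ of the $F\in\cC(H)$, we have $\omega_1(F(t))=1+o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Diagonal families.} Coincidences among the $n_j$ affect the mean by $O(L^3/U)$, so we ignore them. Expand $\prod(1+\chi_j)$, and consider a term involving $\chi_j$. After fixing the third variable, if there is one, this term has the form $\alpha(n_j)\beta(n_2)(\frac{n_2}{n_j})$ with $\alpha,\beta\ll L^2$. By \ref{HB}, its mean is $o(1)$.

The remaining term is $\prod_j\vartheta(n_j)$. Here $n_j$ runs through $U$ consecutive terms of a progression of modulus $q_j=MD^6/|c_j|$. If $\gcd(n_j,q_j)>1$, the mean of $\vartheta(n_j)$ is zero. Otherwise, by \ref{SW}, it is
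\[
\frac{\varphi(W)}W\frac{q_j}{\varphi(q_j)}+o(1)=\rho(D)^{1/3}+o(1).
\]
For $D=1$ the second case always occurs. This proves (i) and (ii), with no exceptions.

\emph{Full families.} Write $m=m(Q)$ and $(g,h)=(Q_{01},Q_{02})$. Then
\[
\det Q=Q_{00}m-b,\qquad b=Q_{22}g^2-2Q_{12}gh+Q_{11}h^2.
\]
So $n$ runs through $U$ consecutive terms of a progression of modulus $q=|mMD^6/c|$, where $H^2\ll q\ll H^2L^{O(1)}$. If $\gcd(n,q)>1$, then $\omega_D(Q)=0$.

Let $y_0=H^3L^{O(1)}$ bound all the terms. For $q$ in the above range and $a\in(\Z/q)^\times$, call $(q,a)$ \emph{exceptional} if $|\mathcal E(y;q,a)|>U/L$ for some $y\le y_0$. If $\gcd(n,q)=1$ and $(q,n)$ is not exceptional, then
\begin{equation}\label{eq:mean}
\omega_D(Q)=\prod_{p\mid D,\ p\nmid m,\ p>w}\Bigl(1-\frac1p\Bigr)^{-1}+o(1).
\end{equation}
Since $q\gg H^2$, we can cut $[0,y_0]$ into $L^{O(1)}$ equal intervals on each of which $\mathcal E(y;q,a)$ varies, by the trivial bound, by at most $U/(2L)$. Applying \ref{BDH} at their endpoints, we find that there are $O_A(H^4L^{-A})$ exceptional pairs, for every $A$.

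We now count the matrices $Q$ for which $(q,n)$ is exceptional. Their entries are bounded by some $R\ll HT^3$. Fix $Q_{11},Q_{12},Q_{22}$ and $a\in(\Z/q)^\times$, and let $m'\gg H^2$ be the largest divisor of $m$ prime to $W$. If $n\equiv a\bmod q$, then $b\equiv-ca\bmod m'$, and $ca$ is prime to $m'$. In particular, no prime factor of $m'$ divides both $Q_{11}$ and $Q_{22}$. We have
\[
Q_{11}b\equiv(Q_{11}h-Q_{12}g)^2,\qquad Q_{22}b\equiv(Q_{22}g-Q_{12}h)^2\pmod m .
\]
Working one prime power at a time, we see that $(g,h)$ lies in at most $\tau(m')$ cosets of a lattice of index $m'$. This lattice contains the independent vectors $(Q_{11},Q_{12})$ and $(Q_{12},Q_{22})$, which have length $O(R)$. So each coset has $O(R^2/m')\ll L^{O(1)}$ points in $[-R,R]^2$.

Let $\nu(m)$ count the triples $(Q_{11},Q_{12},Q_{22})$ with minor $m$, and let $\epsilon(m)$ count the exceptional pairs with the corresponding modulus $q$. Fixing the two off-diagonal entries and using $\sum_{k\le R^2}\tau(k)^2\ll R^2L^3$, we get $\sum\nu(m)^2\ll H^4L^{O(1)}$. We also have $\sum\tau(|m|)^4\ll H^2L^{O(1)}$. Since $\epsilon(m)\le q$, we have $\sum\epsilon(m)^4\ll_AH^{10}L^{-A}$. By H\"older's inequality, the number of $Q$ in question is
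\[
\ll RL^{O(1)}\sum_m\nu(m)\tau(|m|)\epsilon(m)\ll_AH^6L^{O(1)-A/4}.
\]
Each $Q$ equals $F(t)$ for $O(H^{N-6})$ matrices $F$. Taking $A$ large, we deduce (i) from \eqref{eq:mean}.

For (ii) we must also discard the $F$ for which some prime $p>w$ divides both $m$ and $\det Q$. The scheme $m=\det Q=0$ has codimension $2$ in $\A^6$, and has at most an absolute constant times $p^4$ points over $\F_p$. As $t$ is primitive, $F(t)$ is equidistributed modulo $p$, uniformly for $w<p\le H^{1/2}$. These primes therefore account for a proportion $O(1/w)$. By \ref{Ek}, the larger primes account for $O(R^6H^{-1/2})$ matrices $Q$, hence for a proportion $o(1)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:avg}}
Write $\E$ for the mean over $F\in\cC(H)$. Translating $F$ by an element of $M\Z^N$ of size $O(H/T)$ changes the mean of a function bounded by $O(L^6)$ by $O(L^6/T)=o(1)$.

Given $t\in\cT$, choose an integral linear form $\ell$ of height $O(T)$ with $\ell(t)=1$. Translate each active entry $F_{jj}$ by $Mu_j\ell^{d_j}$ and average over the $u_j$. By Lemma \ref{lem:mean}(ii),
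\begin{equation}\label{eq:first}
\E\,\omega(F(t))=\E\,\omega_1(F(t))+o(1)\ge1-O(1/w)-o(1).
\end{equation}

Given $t\neq t'$ in $\cT$, put $D=|\det(t,t')|$. There are integral linear forms $\ell,\ell'$ of height $O(T)$ with $\ell(t)=\ell'(t')=D$ and $\ell(t')=\ell'(t)=0$. Translate each active entry by
\[
MD^{6-d_j}\bigl(u_j\ell^{d_j}+u'_j\ell'^{\,d_j}\bigr),\qquad 1\le u_j,u'_j\le U.
\]
This adds $MD^6u_j$ to its value at $t$ and $MD^6u'_j$ to its value at $t'$. Averaging and using Lemma \ref{lem:mean}(i), we obtain
\begin{equation}\label{eq:second}
\begin{split}
\E\bigl[\omega(F(t))\,\omega(F(t'))\bigr]&=\E\bigl[\omega_D(F(t))\,\omega_D(F(t'))\bigr]+o(1)\\
&\le(1+o(1))\rho(D)^2 .
\end{split}
\end{equation}

Write $\rho(D)^2=\sum_{k\mid D}\gamma(k)$. The function $\gamma$ is multiplicative and supported on squarefree integers prime to $W$, with $0\le\gamma(p)\le7/p$. For such $k$ and fixed $t$, the condition $k\mid D$ places $t'$ in a coset of a lattice of index $kM^2$. By \eqref{eq:T}, it holds for at most $2|\cT|/k+O(T)$ elements $t'\in\cT$. Hence
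\[
\frac1{|\cT|^2}\sum_{t\ne t'}\rho(D)^2\le1+\sum_{1<k\ll T^2}\gamma(k)\Bigl(\frac2k+O\Bigl(\frac1T\Bigr)\Bigr)=1+O(1/w)+o(1).
\]
The terms $t=t'$ contribute $O(L^6|\cT|)=o(|\cT|^2)$ to $\E\,\Xi^2$. By \eqref{eq:first}, \eqref{eq:second} and the Cauchy--Schwarz inequality, the proportion of $F$ with $\Xi(F)>0$ is at least
\[
(\E\,\Xi)^2/\E\,\Xi^2\ge1-O(1/w)-o(1).
\]
This proves the proposition. \qed

\section{Proof of main theorems}
We first combine Sections \ref{sec:link} and \ref{sec:avg}. Throughout, $B$ is larger than $p_0$ and than the absolute values of the fixed entries.

\begin{proposition}\label{prop:main}
Fix $B$. For all $F$ in the family outside a set of density zero, the following holds. If $F$ is admissible modulo every prime $p>B$, then the closure of $X_F(\Q)$ contains
\[
\prod_{v\in S(B)}X_F(\Q_v)\times\prod_{p>B}X_F(\Q_p)^\circ .
\]
\end{proposition}
\begin{proof}
Almost every point of $\Lambda_B$ has $\Delta\ne0$ at each place. So, up to a set of arbitrarily small measure, $\Lambda_B$ is covered by finitely many cells, each contained in a product of neighborhoods given by Lemma \ref{lem:open}(ii). It suffices to treat $F\in\cC_0(H)$ for one such cell $\cC_0$. We then have finitely many non-empty open sets $I=\prod_{v\in S(B)}I_v$, independent of $F$. Each lies in $\prod_{v\in S(B)}\Omega_F(\Q_v)$, and every product of classes contains one of them.

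Fix one such $I$. Call $F\in\cC_0(H)$ \emph{bad} if it is admissible modulo all $p>B$, but there is no $s\in I\cap\Omega_F(\Q)$ with $p^2\nmid\det F(s)$ for all $p>B$. We claim that the bad $F$ have density zero.

Take $w>B$. Let $\mathcal K\subset\Lambda_w$ be the set of $F^*$ which lie above $\cC_0$ and are admissible modulo each prime $B<p\le w$. It is a finite union of cells. For $F^*\in\mathcal K$, choose $t^*_v\in I_v$ for $v\in S(B)$, and choose $t^*_p$ with $\det F^*_p(t^*_p)$ a unit for $B<p\le w$. In a full family we can also arrange that $m(F^*_v(t^*_v))\ne0$ for all $v$, unless $F^*$ lies in a closed set of measure zero. Apply Proposition \ref{prop:avg} to the neighborhood of $t^*$ given by $I$ and the residue classes of the $t^*_p$ for $B<p\le w$.

By compactness, up to a set of measure $1/w$, we can cover $\mathcal K$ by finitely many non-overlapping cells for which the conclusion of that proposition holds. Hence the bad $F$ have upper density $O(1/w)$. Letting $w\to\infty$ proves the claim.

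Now let $F\in\cC_0(H)$ be admissible modulo all $p>B$ and bad for no $I$. Let $S\supset S(B)$ be finite, and let $(x_v)_{v\in S}$ be local points on smooth fibers, with $x_p\in X_F(\Q_p)^\circ$ for $p>B$. There is $s\in\Omega_F(\Q)$ in the class of $\pi(x_v)$ for every $v\in S(B)$, with $p^2\nmid\det F(s)$ for all $p>B$. By Lemma \ref{lem:sing}(i) and Proposition \ref{prop:large}, $s$ is also in the class of $\pi(x_p)$ for every $p\in S\setminus S(B)$. So Lemma \ref{lem:move} shows that $(x_v)_{v\in S}$ lies in the closure of $X_F(\Q)$. We conclude because points on smooth fibers are dense.
\end{proof}

It remains to control the reduction at large primes. Regard $\Delta$ as a polynomial on the family, and let $G$ be the product of its distinct irreducible factors over $\Q$, scaled to be a primitive integral polynomial.

\begin{lemma}\label{lem:sieve}
For each of the following conditions, the upper limit as $H\to\infty$ of the proportion of $F$ of height at most $H$ satisfying it tends to $0$ as $B\to\infty$.
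\begin{enumerate}[label=(\roman*)]
\item $F$ is not admissible modulo some prime $p>B$.
\item $p^2\mid G(F)$ for some prime $B<p\le3H$.
\item The family is diagonal, and $p^2\mid G(F)$ for some prime $p>B$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) In a diagonal family, the inadmissible locus has codimension at least $2$. In a full family this locus is a cone. If it contained a hypersurface, it would meet the linear subspace of diagonal matrices in codimension at most $1$. So \ref{Ek} applies in both cases.

(ii) By \ref{Ek}, we may replace $G$ by one of its irreducible factors, and assume that $p\nmid\partial G/\partial u$ for a variable $u$ occurring in $G$. Once the other variables are fixed, $u$ lies in $O(1)$ classes modulo $p^2$. The proportion is therefore
\[
\ll\sum_{B<p\le3H}(p^{-2}+H^{-1})\ll B^{-1}+(\log H)^{-1}.
\]

(iii) Again we may treat the irreducible factors of $G$ separately. They are the discriminants and the pairwise resultants of the non-constant $f_i$. A non-zero quadratic discriminant is at most $5H^2$ in absolute value, so (ii) covers it. Discriminants of higher degree are covered by (ii) and \ref{BSW}.

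Consider $\Res(f,g)$, where $\deg f=m\le n=\deg g$. The list of types shows that $m\le2$ or $m=n=3$. Dehomogenize, and let $a$ be the leading coefficient of $f$. After discarding a proportion $O(\varepsilon)+o(1)$, we may assume that $f$ is irreducible over $\Q$, has content at most $1/\varepsilon$, and has $|a|\ge\varepsilon H$, and also that $\Res(f,g)\neq0$. From now on implied constants may depend on $\varepsilon$. By (i) and \ref{Ek}, we may assume that $F$ is admissible modulo $p$ and that $p\nmid a$. Then $p^2\mid\Res(f,g)$ implies that $p\ll H^{(m+n)/2}$ and that $p^2\mid g(\xi)$ for one of the at most $m$ roots $\xi\in\Z_p$ of $f$.

Fix $f$, $p$ and $\xi$. Let $\Gamma$ be the image in $\R[t]/(f)\cong\R^m$ of the integral polynomials of degree at most $n$, using the basis $1,\dots,t^{m-1}$. It contains $\Z^m$ with index at most $|a|^{n-m+1}$. The condition $p^2\mid g(\xi)$ defines a sublattice $\Gamma'$ of index $p^2$, so $\Gamma'$ has covolume $\gg p^2H^{-(n-m+1)}$. The complex roots of $f$ are bounded. Hence, if $g$ has non-zero image $z\in\Gamma'$, then
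\[
p^2\le|\Res(f,g)|\ll H^n|z|^m .
\]
So the first minimum of $\Gamma'$ is $\gg(p^2/H^n)^{1/m}$.

The polynomials $g$ of height at most $H$ map to a ball of radius $O(H)$. Each image has $O(1)$ preimages, because two preimages differ by $fh$ with $h$ of bounded size and bounded denominator. The standard bound for lattice points in terms of successive minima now shows that the number of these $g$ with $p^2\mid g(\xi)$ is
\[
\ll\frac{H^{n+1}}{p^2}+\Bigl(\frac{H^{m+n}}{p^2}\Bigr)^{(m-1)/m}+1 .
\]
Sum over $B<p\ll H^{(m+n)/2}$. The first term gives $O(H^{n+1}/B)$ and the last gives $O(H^n)$. The middle term gives $O(H^n\log H)$ if $m\le2$, and $O(H^4B^{-1/3})$ if $m=n=3$. The total proportion is thus $O_\varepsilon(B^{-1/3})+o(1)$. We let $B\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:diag} and \ref{thm:full}]
We may assume that $\Delta(F)\ne0$. Suppose that $F$ is admissible modulo a prime $p>B$ and that $X_F(\Q_p)^\circ\ne X_F(\Q_p)$. The fixed entries are units at $p$, so the matrix $F'$ of Lemma \ref{lem:sing}(ii) is a $\Z_p$-point of the family. It satisfies $G(F')=\Delta(F')=0$. Hence $p^2$ divides both $G(F)$ and $\Delta(F)$.

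In a diagonal family, Proposition \ref{prop:main} and Lemma \ref{lem:sieve}(i), (iii) now give weak approximation outside a set whose upper density tends to $0$ as $B\to\infty$. Since weak approximation does not depend on $B$, Theorem \ref{thm:diag} follows.

In a full family we use Lemma \ref{lem:sieve}(i), (ii) instead, which give $X_F(\Q_p)^\circ=X_F(\Q_p)$ for $B<p\le H$. Letting $B\to\infty$ yields the first assertion of Theorem \ref{thm:full}. For $p>H$, admissibility implies that $X_F(\Q_p)^\circ$ is non-empty, and that it equals $X_F(\Q_p)$ unless $p^2\mid\Delta(F)$. This gives weak approximation off the stated set. Finally, $0<|\Delta(F)|\ll H^{6(r-1)}$, so that set has at most $3r-3$ elements when $H$ is large.
\end{proof}

\section{Points with singular reduction}\label{sec:limit}
We finish by showing that the restriction to $X_F(k)^\circ$ in Proposition \ref{prop:large} is necessary, however large the prime.

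\begin{proposition}
Let $p\ge7$, let $a\in\Z_p^\times$ be a non-square, and let $h\in\Z_p[t]$ be a monic cubic with $t(t-1)h(t)$ separable modulo $p$. The surface
\[
X\colon\quad x_0^2-ax_1^2=t(t-p)(t-1)h(t)\,x_2^2
\]
has admissible reduction and $v_p(\Delta)=2$, and $\Omega(\Q_p)$ has more than one class.
\end{proposition}
\begin{proof}
The first two assertions are clear. The quaternion algebra $\mathcal A=(a,t/(t-1))$ has residue $a$ at $t=0$ and $t=1$, and no other residues on $\P^1$. Since $a$ is a square in the function fields of these two fibers, $\mathcal A$ lies in $\Br X=\Br X_y$ for every model $X_y$. Its value is constant on a smooth dual fiber with a $\Q_p$-point, so it is constant on each class.

The fiber above $t=-p$ is smooth and soluble, because the coefficient of $x_2^2$ has valuation $2$, and $\mathcal A$ is non-zero there. On the other hand, take $t\in\Z_p$ at which this coefficient is a unit. Then $t\in\Omega(\Q_p)$, and $\mathcal A$ vanishes at $t$.
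\end{proof}

Thus, when $p^2\mid\Delta(F)$, weak approximation at $p$ can require a rational point in a new class, which no link provides. For $p\le B$ such points are supplied by Section \ref{sec:avg}. For the primes $p>H$ of Theorem \ref{thm:full}, we can neither construct these points nor show that such primes are rare.

\end{document}
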